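\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[hmargin=2.3cm,vmargin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\xv}{\mathbf{x}}
\newcommand{\yv}{\mathbf{y}}
\newcommand{\zv}{\mathbf{z}}
\newcommand{\kv}{\mathbf{k}}
\newcommand{\ev}{\mathbf{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\jp}[1]{\langle #1\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

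\title[Stabilization of the hydrogen atom]{Stabilization of the hydrogen atom in laser fields of arbitrarily high intensity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a hydrogen atom can withstand linearly polarized laser fields of arbitrarily high intensity, in the dipole approximation. At a fixed, sufficiently high carrier frequency, there is a class of slowly modulated pulses of unbounded peak intensity and duration, all of which leave the atom in its ground state with probability close to one. At every frequency, the lifetime of the dressed atom diverges with the intensity, and a field whose amplitude grows linearly for all times admits infinitely many states that never become free. This establishes the adiabatic and dynamical stabilization predicted in the physics literature.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

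Much of what is rigorously known about ionization by strong oscillating fields comes from solvable models, above all from time-dependent point interactions. Under a generic periodic modulation of any size these models ionize completely \cite{CCLR,CDFM}. Carlone, Correggi, Falconi and Olivieri \cite{CCFO} derived the three-dimensional model from a polaron Hamiltonian, and so identified ionizing configurations of a quantum field. Complete ionization at any strength is also known for a one-dimensional delta well in a dipole field \cite{CLS}, and for hydrogen under certain compactly supported forcings \cite{CLT}. Weak dipole fields acting on real atoms are treated in \cite{Yaj,GGS,MS}. These results leave aside a basic question: \emph{does a stronger field ionize more?}

Around 1990 physicists predicted that, past a certain intensity, it ionizes less. According to the high-frequency theory of \cite{GK}, the electron cloud splits into two distant lobes \cite{PWGM}, and the decay rate of this state tends to zero as the intensity grows \cite{PG}. This is called \emph{adiabatic stabilization}, and it was later argued to occur at every frequency \cite{GSS}. Simulations \cite{SEJ,KSK} suggested that the atom can even survive the switching on and off of such a field, which is called \emph{dynamical stabilization}. The predictions and the long debate about them are reviewed in \cite{Gav}.

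The mathematical results have mostly pointed the other way. Fring, Kostrykin and Schrader \cite{FKS1,FKS2} fixed the shape and duration of a pulse and let its amplitude diverge. The ionization probability then tends to one if the pulse transfers momentum to a free electron (see also \cite{FPS}). If the pulse produces neither momentum nor displacement, part of the state survives, but only because it has had a finite time to spread. High-frequency averaging theorems such as \cite{AAHM} do not settle the question either, since they need a frequency that depends on the amplitude and on the duration. To our knowledge, neither form of stabilization has been proved.

In this paper we prove both for the hydrogen atom, with the exact Coulomb potential. The difficulty is a competition between two time scales. Let $\alpha$ be the excursion of a free electron in the field. The two lobes are at distance $2\alpha$ and are very weakly bound, so carrying them out and back takes a time at least of order $\alpha$. During each period, close collisions with the nucleus emit a wave whose norm is about $\alpha^{-1}$. Adding up these norms gives no bound that is uniform in the intensity. We show that waves emitted in different periods are almost orthogonal, even after they have been scattered again by the nucleus, and this gains a power of $\alpha$.

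\medskip

The atomic model and its averaged counterpart are introduced in \S\ref{sec:model} and \S\ref{sec:avg}, and the results are stated in \S\ref{sec:results}. In \S\ref{sec:adiabatic} we construct an approximate solution of the averaged equation. In \S\ref{sec:osc} we show that it also follows the true dynamics.

\medskip

Vectors are written in boldface, $\ev=(1,0,0)$ is the polarization axis, $\rho(\xv)$ is the distance from that axis, and $\jp{\,\cdot\,}=(1+|\cdot|^2)^{1/2}$. Calligraphic operators refer to the averaged model. The norm without subscript is that of $L^2(\R^3)$. An integer $m$ and a number $\delta\in(0,1/5]$ are fixed throughout, and all constants may depend on them.

\subsection{Atomic model}\label{sec:model}

In suitable units the Hamiltonian is
\begin{equation}\label{eq:lab}
-\Delta-\frac1{|\xv|}+E(t)\,x_1,\qquad E(t)=\tfrac12\,\ddot c(t),\qquad c(t)=\alpha(t)\cos(\omega t+\theta).
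\end{equation}
Here $\omega>0$ is the carrier frequency, $\theta\in\R$ is the carrier phase and $\alpha(t)\geq0$ is the \emph{envelope}. For constant $\alpha$ the field is monochromatic with amplitude $\alpha\omega^2/2$, so at fixed frequency high intensity means large $\alpha$.

We use the Kramers--Henneberger frame \cite{Hen}. Writing the wave function as
\[
\exp\Big(-\tfrac i2\dot c(t)x_1-\tfrac i4\textstyle\int^t\dot c^2\Big)\,u(\xv+c(t)\ev,t)
\]
turns the Schr\"odinger equation for \eqref{eq:lab} into
\begin{equation}\label{eq:H}
i\partial_tu=H(t)u,\qquad H(t)=-\Delta-\frac1{|\xv-c(t)\ev|}.
\end{equation}
The two frames agree, up to a constant phase, whenever $\alpha=\dot\alpha=0$. For $c\in C^2$ the unitary propagator $U(t,s)$ of \eqref{eq:H} exists and preserves $H^2(\R^3)$. This follows from Kato's theorem \cite[Thm.~X.70]{RS} applied to the translated operators $-\Delta+i\dot c\,\partial_1-|\xv|^{-1}$, whose domain is $H^2$. If $\psi(t)$ is bounded in $H^2$ and Lipschitz in $L^2$, Duhamel's formula gives
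\begin{equation}\label{eq:duhamel}
\|U(t,s)\psi(s)-\psi(t)\|=\Big\|\int_s^t\dd\tau\,U(t,\tau)\big(i\partial_\tau-H(\tau)\big)\psi(\tau)\Big\|.
\end{equation}

\subsection{Averaged dynamics}\label{sec:avg}

Averaging $H(t)$ over the carrier phase gives
\begin{equation}\label{eq:avg}
\cH_\alpha=-\Delta+\cV_\alpha,\qquad \cV_\alpha(\xv)=-\frac1{2\pi}\int_0^{2\pi}\frac{\dd\sigma}{|\xv-\alpha\cos\sigma\,\ev|}.
\end{equation}
Let $\mathscr H_m$ be the space of $L^2$ functions that are even in $x_1$ and have angular momentum $m$ about the axis. The lowest eigenvalue $e_\alpha$ of $\cH_\alpha$ on $\mathscr H_m$ is simple (Lemma \ref{lem:gap}). We denote by $\varphi_\alpha$ the normalized eigenfunction whose dependence on $(x_1,\rho)$ is positive. For $m=0$, $\varphi_0$ is the ground state of hydrogen. In general it is the circular state with principal quantum number $|m|+1$.

For large $\alpha$ the binding energy is of order $\alpha^{-2/3}$, and $\varphi_\alpha$ consists of two lobes of size $\alpha^{1/3}$ around the turning points $\pm\alpha\ev$. If the envelope varies, the lobes must move with velocities $\pm\dot\alpha\ev$. We therefore define the \emph{dressed state}
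\begin{equation}\label{eq:dressed}
\Psi_t(\xv):=e^{i\dot\alpha(t)|x_1|/2}\,\varphi_{\alpha(t)}(\xv).
\end{equation}

\subsection{Main results}\label{sec:results}

We first specify the fields under consideration.

\begin{definition}[Slow envelopes and pulse profiles]\mbox{}\\
Given $v>0$, a non-negative $C^4$ function $\alpha$ on an interval is \emph{$v$-slow} if
\begin{equation}\label{eq:slow}
|\dot\alpha|\leq v,\qquad |\alpha^{(k)}|\leq v^k(1+\alpha)^{1-k-\delta}\quad\text{for }k=2,3,4.
\end{equation}
Given $M>0$, the class $\mathscr P_M$ consists of the $1$-slow functions $a$, defined on some $[0,S]$ or on $[0,\infty)$, such that:
\begin{itemize}
\item $a$ and $\dot a$ vanish at the finite endpoints of the interval;
\item $a$ is non-decreasing, or first non-decreasing and then non-increasing;
\item $\int(1+a(s))^{-8/7}\,\dd s\leq M$.
\end{itemize}
\end{definition}

The point of the main theorem is that its constants do not depend on the peak value or on the duration of the pulse.

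\begin{thm}[Dynamical stabilization]\label{thm:pulse}\mbox{}\\
Let $M,\varepsilon>0$. For every sufficiently small $v>0$ there is $\omega_0<\infty$ with the following property. For all $\omega\geq\omega_0$, all $\theta\in\R$ and all $a\in\mathscr P_M$, the evolution with envelope $\alpha(t)=a(vt)$ satisfies
\[
\big|\jp{\Psi_t|U(t,0)\varphi_0}\big|^2\geq1-\varepsilon
\]
throughout the pulse. In particular, at the end of a finite pulse the atom is found in its initial state $\varphi_0$ with probability at least $1-\varepsilon$.
\end{thm}

\begin{remark}[Unbounded intensity]\mbox{}\\
For $M$ large, $\mathscr P_M$ contains finite pulses with arbitrarily high peaks. Let $b$ be smooth and non-decreasing, with $b=0$ near $0$ and $b(w)=w^{9/10}$ for $w\geq1$. Set $a=b\circ w$, where $w(s)=\lambda s(1-s/S)$ and $S\geq1/\lambda$. Then $|\dot w|\leq\lambda$ and $|\ddot w|\leq C\lambda^2/(1+w)$, so that $|a^{(k)}|\leq C\lambda^k(1+w)^{9/10-k}$. For a small fixed $\lambda$, all these profiles belong to one class $\mathscr P_M$, and their peaks diverge as $S\to\infty$. The duration diverges too, so a free electron would have spread away entirely.
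\end{remark}

A high frequency is needed only to cross the range of moderate intensities. Beyond that range the dressed state follows the true dynamics at every frequency.

\begin{thm}[Effective dynamics at high intensity]\label{thm:eff}\mbox{}\\
Let $\omega_*,v_*>0$. There are $\alpha_*,C<\infty$ such that the following holds for all $\omega\geq\omega_*$ and $\theta\in\R$. If $\alpha\geq\alpha_*$ is $v_*$-slow on an interval $I$, there is a real function $\vartheta$ on $I$ such that, for all $s\leq t$ in $I$,
\begin{equation}\label{eq:eff}
\big\|U(t,s)e^{-i\vartheta(s)}\Psi_s-e^{-i\vartheta(t)}\Psi_t\big\|\leq C\Big(\min_{[s,t]}\alpha\Big)^{-\delta/2}+C\int_s^t\dd\tau\,\frac{\log\alpha(\tau)}{\alpha(\tau)^{7/6}}.
\end{equation}
\end{thm}

\begin{remark}[Adiabatic stabilization]\mbox{}\\
For a monochromatic field of any fixed frequency, \eqref{eq:eff} shows that $|\jp{\varphi_\alpha|U(t,0)\varphi_\alpha}|\to1$ as $\alpha\to\infty$, whenever $t=o(\alpha^{7/6}/\log\alpha)$. The lifetime thus diverges with the intensity, and much faster than the orbital time $\alpha^{2/3}$. We do not expect the exponent $7/6$ to be optimal: the formal theory gives $2$, up to logarithms. What matters in Theorems \ref{thm:pulse} and \ref{thm:perm} is that it exceeds $1$.
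\end{remark}

\begin{thm}[Permanent stabilization]\label{thm:perm}\mbox{}\\
Let $\omega>0$ and $\theta\in\R$ be arbitrary. Let $\alpha$ be $v$-slow on $[t_0,\infty)$ for some $v$, with $\alpha(t)\to\infty$ and $\int^\infty\alpha^{-7/6}\log\alpha\,\dd t<\infty$. Then there are a unit vector $u_0$ and a real function $\vartheta$ such that
\[
\lim_{t\to\infty}\big\|U(t,t_0)u_0-e^{-i\vartheta(t)}\Psi_t\big\|=0.
\]
The vectors obtained for different $m\in\Z$ are orthogonal. The hypotheses hold, with a suitable $\delta$, for $\alpha(t)=Ft^\beta$ on $[1,\infty)$, for all $F>0$ and $6/7<\beta\leq1$.
\end{thm}

\begin{remark}[In what sense the electron stays bound]\mbox{}\\
Take $\alpha(t)=Ft$. The dressed atom expands, so the probability in a fixed ball still tends to zero. However, twice per period one lobe, which carries half of the probability, is within a distance of order $t^{1/3}$ from the nucleus. The momentum distribution of $U(t,t_0)u_0$ converges to two point masses at $\pm F\ev/2$. The solution is therefore not asymptotically free, even with a long-range phase modification, because the limit distribution would then be absolutely continuous. Yafaev \cite{Yaf} found similar channels for potentials that decay slowly in time.
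\end{remark}

\begin{remark}[Role of the Coulomb tail]\mbox{}\\
If the binding potential is bounded and compactly supported, its average tends to zero in $L^{3/2}$ as $\alpha\to\infty$, and eventually has no bound state. The mechanism is thus absent from short-range models of the atom. We also stress that the theorems concern \eqref{eq:lab}, which neglects magnetic and relativistic effects.
\end{remark}

\section{Approximation of the Averaged Dynamics}\label{sec:adiabatic}

In this section we construct an approximate solution of $i\partial_t\psi=\cH_{\alpha(t)}\psi$. The usual adiabatic theorem is not enough, because the lobes may move by many times their own size during one orbital period. There are three steps:
\begin{itemize}
\item pointwise bounds that are uniform in $\alpha$ (Lemma \ref{lem:loc});
\item a lower bound on the spectral gap (Lemma \ref{lem:gap}), which follows the scaling found in \cite{PWGM};
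\item an adiabatic expansion in a frame that expands with $\alpha$ (Proposition \ref{pro:ad}).
\end{itemize}
Expanding frames are used for Coulomb collisions in \cite{SV}, and the first-order adiabatic corrector is classical \cite{ASY}.

We set
\[
L:=\alpha^{1/3},\qquad d(\xv):=\min_\pm|\xv\mp\alpha\ev|,\qquad D(\xv):=\jp{d(\xv)/L}.
\]
Near a turning point the potential is described by
\[
\cW(\xv):=-\frac1{\pi\sqrt2}\int_0^\infty\frac{\dd s}{\sqrt s\,|\xv+s\ev|}.
\]
This function is homogeneous of degree $-1/2$. Estimating it on the unit sphere gives
\begin{equation}\label{eq:W}
C^{-1}|\xv|^{-1/2}\leq|\cW(\xv)|\leq C|\xv|^{-1/2}\big(1+\log(|\xv|/\rho)\big)\leq C\rho^{-1/2}.
\end{equation}
The charge in \eqref{eq:avg} is spread over $[-\alpha,\alpha]\ev$ with the arcsine density $\pi^{-1}(\alpha^2-s^2)^{-1/2}$. For $x_1\geq0$ the left half of the segment contributes no more than the right half. Therefore
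\begin{equation}\label{eq:VW}
|\cV_\alpha(\xv)|\leq C\alpha^{-1/2}|\cW(\xv-\alpha\ev)|\quad(x_1\geq0),\qquad \lim_{\alpha\to\infty}L^2\cV_\alpha(\alpha\ev+L\yv)=\cW(\yv),
\end{equation}
where the limit holds off the axis, by dominated convergence. Hence the $L^4$ norms of the rescaled potential $L^2\cV_\alpha(L\,\cdot)$ on unit balls are bounded. They tend to zero as the ball moves away from the rescaled turning points. Both statements are uniform in $\alpha>0$, and they imply
\begin{equation}\label{eq:rel}
\|\Delta f\|+\|\cV_\alpha f\|\leq C\big(\|\cH_\alpha f\|+L^{-2}\|f\|\big).
\end{equation}

We call a family of functions $f$, depending on $\alpha$ and possibly on other parameters, \emph{localized} if for every $n$ there is a uniform constant $C_n$ such that
\begin{equation}\label{eq:loc}
|f|+L|\nabla f|+\frac{L^2|\Delta f|}{1+L^2|\cV_\alpha|}\leq C_nL^{-3/2}D^{-n}.
\end{equation}

\begin{lemma}\label{lem:loc}\mbox{}\\
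Let $f\in H^2$ satisfy $\|f\|\leq C$ and $(\cH_\alpha+b)f=g$. Assume that $b$ is a real function with $C^{-1}\leq L^2b\leq C$, and that $L^2|g|\leq C_n(1+L^2|\cV_\alpha|)L^{-3/2}D^{-n}$ for all $n$. Then $f$ is localized.
\end{lemma}

\begin{proof}
Rescale lengths by $L$, and write $\cV$ for the rescaled potential. Let $w=\min\{(R^2+d^2)^{n/2},N\}$, so that $|\nabla w|\leq nw/R$. Testing the equation with $w^2f$ gives
\[
\|\nabla(wf)\|^2+\jp{wf|(b+\cV-|\nabla w|^2/w^2)wf}=\mathrm{Re}\jp{wf|wg}.
\]
For $R$ large, the local $L^4$ bounds and Sobolev's inequality give, for all $h\in H^1$,
\[
|\jp{h|\cV h}|\leq\tfrac12\|\nabla h\|^2+\tfrac14(\inf b)\|h\|^2+C\|h\|^2_{L^2(d\leq R)}.
\]
We also take $R$ so large that $n^2/R^2\leq\frac14\inf b$. Since $\|wg\|\leq C$, it follows that $\|wf\|\leq C$ uniformly in $N$.

On unit balls, the $L^2$ norm of $f$ and the $L^4$ norm of $g$ are therefore $O(D^{-n})$ for every $n$. The interior $H^2$ estimate gives the same bound for $\sup|f|$, and then the equation gives it for the local $L^4$ norm of $\Delta f$. The interior $W^{2,4}$ estimate bounds $\sup|\nabla f|$. The pointwise bound on $\Delta f$ is read off from the equation.
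\end{proof}

\begin{lemma}\label{lem:gap}\mbox{}\\
For every $\alpha\geq0$, the bottom $e_\alpha$ of the spectrum of $\cH_\alpha$ on $\mathscr H_m$ is a simple, isolated, negative eigenvalue. The map $\alpha\mapsto\varphi_\alpha$ on $[0,\infty)$ is locally Lipschitz in $L^2$ and locally bounded in $H^2$. For each $\alpha_*>0$ there is $C$ such that, for $\alpha\geq\alpha_*$, we have $C^{-1}\leq-L^2e_\alpha\leq C$, and the rest of the spectrum on $\mathscr H_m$ lies above $e_\alpha+C^{-1}L^{-2}$.
\end{lemma}

\begin{proof}
The potential $\cV_\alpha$ is $\Delta$-compact, and its Coulomb tail produces negative eigenvalues for every $m$. The Perron--Frobenius argument in the half-plane $(x_1,\rho)$ shows that the lowest one is simple and has a positive, hence even, eigenfunction. By Hardy's inequality,
\[
\|\cV_\alpha f\|\leq2\|\nabla f\|,\qquad|\jp{f|(\cV_\alpha-\cV_{\alpha'})g}|\leq4|\alpha-\alpha'|\,\|\nabla f\|\|\nabla g\|.
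\]
This gives the regularity in $\alpha$. It also gives the last two claims when $\alpha$ ranges in a compact subset of $(0,\infty)$.

It remains to consider $\alpha\to\infty$. By \eqref{eq:W} and the same argument, $-\Delta+\cW$ has a simple lowest eigenvalue $e_\infty<0$ on the functions of angular momentum $m$. The bound \eqref{eq:VW} gives $L^2e_\alpha\geq-C$. Compactly supported trial functions, rescaled and placed symmetrically at the turning points, give $\limsup L^2e_\alpha\leq e_\infty$.

Suppose that the gap bound fails along a sequence $\alpha\to\infty$. Then there are two orthonormal eigenfunctions in $\mathscr H_m$ whose eigenvalues, multiplied by $L^2$, converge along a subsequence to numbers not larger than $e_\infty$. They are localized by Lemma \ref{lem:loc}. Restrict them to $x_1>0$, multiply them by $\sqrt2$ and rescale them around $\alpha\ev$. By \eqref{eq:loc} a subsequence converges in $L^2$. By \eqref{eq:VW} the limits are two orthonormal eigenfunctions of $-\Delta+\cW$, with angular momentum $m$ and eigenvalues at most $e_\infty$. This contradicts the simplicity of $e_\infty$.
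\end{proof}

\begin{proposition}[Adiabatic solution]\label{pro:ad}\mbox{}\\
Given $\alpha_*,v_*>0$, there are $\kappa,C>0$ with the following property. Let $v\leq v_*$ and let $\alpha$ be $v$-slow on an interval $I$, with $\alpha\geq\alpha_*$ and $v^2\alpha^{-\delta/2}\leq\kappa$. Then there is $\psi\in C^1(I;L^2)\cap C(I;H^2)$ of the form
\[
\psi=e^{i(\Sigma-\vartheta(t))}\xi,\qquad\Sigma(\xv,t)=\frac{\dot\alpha\,(|\xv|^2+\alpha^2)}{4\alpha},
\]
with $\vartheta$ real and $\xi$ localized, such that
\begin{equation}\label{eq:ad}
\|(i\partial_t-\cH_\alpha)\psi\|\leq Cv^2\alpha^{-4/3},\qquad\|\psi(t)-e^{-i\vartheta(t)}\Psi_t\|\leq Cv\,\alpha^{-\delta/2}.
\end{equation}
The constants in \eqref{eq:loc} for $\xi$ depend only on $\alpha_*$ and $v_*$.
\end{proposition}

\begin{proof}
\emph{The expanding frame.} Let $(T_\alpha f)(\xv)=\alpha^{-3/2}f(\xv/\alpha)$. A prime will denote the time derivative taken after conjugation by $T_\alpha$. Thus
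\[
f':=T_\alpha\partial_tT_\alpha^{-1}f=\partial_tf+\frac{\dot\alpha}{\alpha}\big(\xv\cdot\nabla+\tfrac32\big)f,
\]
and similarly for operators. A direct computation gives
\begin{equation}\label{eq:frame}
e^{-i\Sigma}(i\partial_t-\cH_\alpha)e^{i\Sigma}f=if'-(\cH_\alpha+\ddot\alpha q+\gamma)f,\qquad q(\xv)=\frac{|\xv|^2-\alpha^2}{4\alpha},
\end{equation}
where $\gamma=(\dot\alpha^2+2\alpha\ddot\alpha)/4$ is a real function of time.

The inertial potential $\ddot\alpha q$ may be unbounded from below, so we truncate it. Let $\chi$ be smooth and real, with $\chi(s)=s$ for $|s|\leq1$ and with compactly supported derivative. Put
\[
\ell=\alpha^{1/3+\delta/2},\qquad\tilde q=\ell\,\chi(q/\ell),\qquad\cK=\cH_\alpha+\ddot\alpha\tilde q.
\]
By \eqref{eq:slow}, $\|\ddot\alpha\tilde q\|_\infty\leq Cv^2\alpha^{-\delta/2}L^{-2}$. For $\kappa$ small, the spectral bounds of Lemma \ref{lem:gap} therefore persist for $\cK$. Let $e$ be its lowest eigenvalue on $\mathscr H_m$, let $\phi$ be the eigenfunction normalized like $\varphi_\alpha$, and let $\cR$ be the reduced resolvent at $e$. Then
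\begin{equation}\label{eq:pert}
\|\phi-\varphi_\alpha\|\leq Cv^2\alpha^{-\delta/2},\qquad\|\cR\|\leq CL^2.
\end{equation}

\emph{Time derivatives.} By the homogeneity of the Coulomb potential,
\[
T_\alpha^{-1}\cK T_\alpha=-\alpha^{-2}\Delta+\alpha^{-1}\cV_1+\ddot\alpha\,\ell\,\chi\Big(\frac{\alpha(|\xv|^2-1)}{4\ell}\Big).
\]
This is a $C^2$ family of bounded operators from $H^2$ to $L^2$, and its singularities do not move. By \eqref{eq:slow}, the derivatives $\cK'$ and $\cK''$ have the form
\begin{equation}\label{eq:Kder}
(v/\alpha)^k\big(O(1)\Delta+O(1)\cV_\alpha+b_k\big),\qquad\|b_k\|_\infty\leq CL^{-2},
\end{equation}
with $k=1$ and $k=2$ respectively. Represent the eigenprojection and $\cR$ as contour integrals of the resolvent over a circle around $e$, whose radius is a small multiple of $L^{-2}$. By \eqref{eq:rel} and \eqref{eq:Kder}, each derivative costs a factor $Cv/\alpha$:
\[
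\|\phi'\|\leq C\frac v\alpha,\qquad\|\phi''\|\leq C\frac{v^2}{\alpha^2},\qquad|\dot e|\leq C\frac v\alpha L^{-2},\qquad\|\cR'\|\leq C\frac v\alpha L^2.
\]
Our normalization gives $\phi'\perp\phi$. The corrector $\eta:=\cR\phi'$ thus satisfies
\begin{equation}\label{eq:eta}
(\cK-e)\eta=\phi',\qquad\|\eta\|\leq Cv\,\alpha^{-1/3},\qquad\|\eta'\|\leq Cv^2\alpha^{-4/3}.
\end{equation}
We now apply Lemma \ref{lem:loc} three times, with $b=\ddot\alpha\tilde q-e$. First, $\phi$ is localized. Next, $(\cK-e)\phi'=(\dot e-\cK')\phi$ and \eqref{eq:Kder} show that $(\alpha/v)\phi'$ is localized. Finally, \eqref{eq:eta} shows that $(\alpha^{1/3}/v)\eta$ is localized. Hence so is $\xi:=\phi+i\eta$.

\emph{Conclusion.} Choose $\dot\vartheta=e+\gamma$. Since $i\xi'-(\cK-e)\xi=-\eta'$, formula \eqref{eq:frame} gives
\[
\|(i\partial_t-\cH_\alpha)\psi\|\leq\|\eta'\|+|\ddot\alpha|\,\|(q-\tilde q)\xi\|.
\]
We have $|q|\leq CLD^2$, and $q=\tilde q$ where $|q|\leq\ell$. Hence $|q-\tilde q|\leq C_nL(L/\ell)^nD^{2n+2}$ for every $n$. As $L/\ell=\alpha^{-\delta/2}$, a large $n$ gives the first bound in \eqref{eq:ad}. The second follows from \eqref{eq:pert}, \eqref{eq:eta} and
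\[
\big|\Sigma-\tfrac12\dot\alpha|x_1|\big|=\frac{|\dot\alpha|\,d^2}{4\alpha}\leq v\,\alpha^{-1/3}D^2.
\]
The stated regularity of $\psi$ holds because $T_\alpha^{-1}\xi$ is $C^1$ with values in $H^2$ and $\xi$ decays rapidly, locally uniformly in time.
\end{proof}

\section{Control of Oscillations}\label{sec:osc}

We now compare the averaged dynamics with the true one. Constants in this section may depend on $\alpha_*$, $v_*$ and $\omega_*$, but not on $\omega\geq\omega_*$ or on $\theta$.

\begin{proposition}[Averaging at high intensity]\label{pro:osc}\mbox{}\\
Let $\psi$ be as in Proposition \ref{pro:ad}, and assume that $\alpha\geq\max\{2,(2v_*)^{3/2}\}$ on $[s,t]\subset I$. Then
\[
\|U(t,s)\psi(s)-\psi(t)\|\leq C\Big(\min_{[s,t]}\alpha\Big)^{-1/2}+C\int_s^t\dd\tau\,\frac{\log\alpha(\tau)}{\alpha(\tau)^{7/6}}.
\]
\end{proposition}

The long-range part of the oscillating potential can be removed by an eikonal phase. For $r>0$, split
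\[
\frac1{|\xv|}=Y_r+Z_r,\qquad Y_r(\xv)=\frac{e^{-|\xv|/r}}{|\xv|},\qquad\text{so that}\quad\Delta Z_r=-r^{-2}Y_r.
\]
Set $c_\sigma(t)=\alpha(t)\cos(\omega t+\theta+\sigma)$, so that $c_0=c$, and define
\[
\Phi(\xv,t)=\frac1\omega\int_0^{2\pi}\dd\sigma\,\frac{\sigma-\pi}{2\pi}\,Z_r(\xv-c_\sigma(t)\ev).
\]
An integration by parts in $\sigma$ shows that
\[
\partial_t\Phi=Z_r(\xv-c\,\ev)-\frac1{2\pi}\int_0^{2\pi}\dd\sigma\,Z_r(\xv-c_\sigma\ev)+\dot\alpha\,\partial_\alpha\Phi.
\]
Multiplication by $e^{i\Phi}$ preserves $H^2$. For every $\psi$ as in \eqref{eq:duhamel} we obtain
\begin{multline}\label{eq:gauge}
e^{-i\Phi}(i\partial_t-H(t))e^{i\Phi}\psi=(i\partial_t-\cH_\alpha)\psi+\int\dd\nu(\sigma)\,Y_r(\xv-c_\sigma\ev)\psi\\
+2i\nabla\Phi\cdot\nabla\psi-\dot\alpha\,(\partial_\alpha\Phi)\psi-|\nabla\Phi|^2\psi,
\end{multline}
where $\nu$ is the finite complex measure
\[
\nu=\delta_0-\Big(1+\frac{i(\sigma-\pi)}{\omega r^2}\Big)\frac{\dd\sigma}{2\pi}\qquad\text{on }[0,2\pi).
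\]
The integral against $\nu$ describes close collisions. It is too large to be estimated in norm under the time integral in \eqref{eq:duhamel}. The next lemma provides the required cancellation.

\subsection{Moving sources}

Write $Y=Y_1$. We call $J\subset[s,t]$ a \emph{window} if it is an interval of length at most $A^{1/3}$, where $A$ is the value of $\alpha$ at its left endpoint. Under the hypothesis of Proposition \ref{pro:osc}, $A/2\leq\alpha\leq3A/2$ on $J$.

\begin{lemma}\label{lem:source}\mbox{}\\
For every window $J$, all $\sigma\in\R$ and $\zv\in\R^3$, and every bounded measurable $\mu:J\to\mathbb C$,
\[
\Big\|\int_J\dd\tau\,\mu(\tau)\,U(t,\tau)Y(\,\cdot-c_\sigma(\tau)\ev-\zv)\Big\|\leq CA^{-1/3}\log A\,\big(\|\mu\|_{L^\infty(J)}+\|\mu\|_{L^1(J)}\big).
\]
\end{lemma}

\begin{proof}
\emph{Occupation times.} Let $J'\subset J$ be an interval of length at most one, and let $A'$ be a value of $\alpha$ on it. Then $c_\sigma(\tau)=A'\cos(\omega\tau+\theta+\sigma)+O(1)$ on $J'$, and $J'$ is covered by full periods of total length at most $1+2\pi/\omega_*$. Let $n_l$ be the time that $c_\sigma$ spends in $[l,l+1)$ during $J'$. Comparison with the arcsine law gives $n_l=0$ for $|l|\geq A'+C$, and $n_l\leq C(A\jp{A'-|l|})^{-1/2}$ otherwise. Consequently, for all $y\in\R$ and $R\geq1$,
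\begin{equation}\label{eq:occ}
\sum_{l\in\Z}n_l^2\leq C\,\frac{\log A}A,\qquad\big|\{\tau\in J':|c_\sigma(\tau)-y|\leq R\}\big|\leq C\Big(\frac RA\Big)^{1/2}.
\end{equation}

\emph{Reduction to the free evolution.} Let $J=[t_1,t_2]$ and define
\[
X(\tau)=\int_{t_1}^\tau\dd\tau'\,\mu(\tau')\,e^{i(\tau-\tau')\Delta}Y(\,\cdot-c_\sigma(\tau')\ev-\zv).
\]
By Duhamel's formula and the unitarity of $U$, the norm to be estimated is at most
\begin{equation}\label{eq:two}
\|X(t_2)\|+\int_J\dd\tau\,\big\||\xv-c(\tau)\ev|^{-1}X(\tau)\big\|.
\end{equation}
The formula is justified by pairing with $H^2$ solutions of \eqref{eq:H}, because \eqref{eq:kernel} below makes the integral absolutely convergent.

\emph{The emitted wave.} Put $\hat\mu(\lambda,k_1)=\int_J\dd\tau\,\mu(\tau)e^{i\lambda\tau-ik_1c_\sigma(\tau)}$. The source moves on a line parallel to $\ev$. In Plancherel's formula we can therefore integrate over the transverse momentum by means of the variable $\lambda=|\kv|^2$:
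\[
\|X(t_2)\|^2=C\int_\R\dd k_1\int_{k_1^2}^\infty\dd\lambda\,\frac{|\hat\mu(\lambda,k_1)|^2}{(1+\lambda)^2}\leq C\int_{\R^2}\dd k_1\,\dd\lambda\,\frac{|\hat\mu(\lambda,k_1)|^2}{\jp\lambda^{5/4}\jp{k_1}^{3/2}}.
\]
Both weights are analytic in the strip $|\mathrm{Im}\,\cdot\,|<1$ and integrable on its horizontal lines, so their Fourier transforms are $O(e^{-|\cdot|/2})$. Hence
\[
\|X(t_2)\|^2\leq C\|\mu\|_\infty^2\int_{J\times J}\dd\tau\,\dd\tau'\,e^{-|\tau-\tau'|/2}\,e^{-|c_\sigma(\tau)-c_\sigma(\tau')|/2}.
\]
Divide the $(\tau,c_\sigma)$-plane into unit squares. By Young's inequality on $\Z^2$, the double integral is at most $C$ times the sum of the squared occupation times of these squares. By \eqref{eq:occ}, that sum is at most $CA^{1/3}\cdot A^{-1}\log A$. This bounds the first term of \eqref{eq:two}.

\emph{Rescattering.} Since $Y$ is radial, $|\xv|(e^{i\tau\Delta}Y)(\xv)=(e^{i\tau\partial^2}g)(|\xv|)$, where $g(y)=\mathrm{sgn}(y)e^{-|y|}$ on $\R$. The function $g$ is integrable and its derivative is a finite measure. Thus $e^{i\tau\partial^2}g$ and its derivative are $O(|\tau|^{-1/2})$. Moreover $e^{i\tau\partial^2}g=O(1)$, because Fresnel integrals are bounded. As $e^{i\tau\partial^2}g$ is odd, we get
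\[
|e^{i\tau\Delta}Y(\xv)|\leq C\min\big\{|\tau|^{-1/2},\ \jp\tau^{-1/2}|\xv|^{-1}\big\}.
\]
For $b>0$ we have $\int\dd\xv\,(|\xv|+b)^{-2}|\xv-\yv|^{-2}\leq C/(b+|\yv|)$. Taking $b=\min\{1,|\tau|^{1/2}\}$ gives
\begin{equation}\label{eq:kernel}
\big\||\xv-\yv|^{-1}e^{i\tau\Delta}Y\big\|\leq C\,k(\tau)\jp\yv^{-1/2},\qquad k(\tau):=\min\{|\tau|^{-1/4},|\tau|^{-1/2}\}.
\end{equation}
The second term of \eqref{eq:two} is therefore at most
\[
C\|\mu\|_1\,\sup_{\tau'\in J,\ y\in\R}\int_J\dd\tau\,k(\tau-\tau')\jp{c(\tau)-y}^{-1/2}.
\]
By \eqref{eq:occ}, the decreasing rearrangement of $\jp{c(\cdot)-y}^{-1/2}$ on a unit interval is at most $C\min\{1,(\tau\sqrt A)^{-1}\}$. The region $|\tau-\tau'|\leq1$ thus contributes at most
\[
C\int_0^1\dd\tau\,\tau^{-1/4}\min\{1,(\tau\sqrt A)^{-1}\}\leq CA^{-3/8}.
\]
The rest contributes at most $C\sum_{1\leq j\leq A^{1/3}}j^{-1/2}A^{-1/2}\log A\leq CA^{-1/3}\log A$.
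\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:osc}]
We apply \eqref{eq:duhamel} to $e^{i\Phi}\psi$, using \eqref{eq:gauge} with $r=1$. The total variation of $\nu$ is then uniformly bounded. Since $\xi$ is localized and $|\nabla\Sigma|+|\Delta\Sigma|\leq CD$, the bounds \eqref{eq:W} and \eqref{eq:VW} give
\begin{equation}\label{eq:psi}
|\psi|+|\nabla\psi|+\frac{|\Delta\psi|}{1+\rho^{-1/2}}\leq C\alpha^{-1/2}D^{-1},\qquad|\nabla\xi|\leq C\alpha^{-5/6}.
\end{equation}

\emph{The phase.} We have $|Z_1(\yv)|+|\yv\cdot\nabla Z_1(\yv)|\leq C\jp\yv^{-1}$ and $|\nabla Z_1(\yv)|\leq C\jp\yv^{-2}$. By the arcsine law, $\int\dd\sigma\,\jp{\xv-c_\sigma\ev}^{-1}\leq C\alpha^{-1/2}$. Hence
\begin{equation}\label{eq:Phi}
\|\Phi\|_\infty+\|\nabla\Phi\|_\infty+\|(\alpha\partial_\alpha+\xv\cdot\nabla)\Phi\|_\infty\leq C\alpha^{-1/2}.
\end{equation}
Furthermore,
\[
\|\nabla\Phi\|^2\leq C\iint\frac{\dd\sigma\,\dd\sigma'}{\jp{c_\sigma-c_{\sigma'}}}\leq C\alpha^{-2/3}\iint\frac{\dd\sigma\,\dd\sigma'}{|\cos\sigma-\cos\sigma'|^{2/3}}\leq C\alpha^{-2/3}.
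\]
Since $\nabla\Sigma=\dot\alpha\xv/(2\alpha)$, the second line of \eqref{eq:gauge} equals
\[
2ie^{i(\Sigma-\vartheta)}\nabla\Phi\cdot\nabla\xi-\frac{\dot\alpha}\alpha\big[(\alpha\partial_\alpha+\xv\cdot\nabla)\Phi\big]\psi-|\nabla\Phi|^2\psi.
\]
The three terms have norms $O(\alpha^{-7/6})$, $O(\alpha^{-3/2})$ and $O(\alpha^{-4/3})$. By \eqref{eq:ad}, the term $(i\partial_t-\cH_\alpha)\psi$ has norm $O(\alpha^{-4/3})$. All of these can be estimated under the time integral.

\emph{Close collisions.} Since $(1-\Delta)Y=4\pi\delta_0$, we have
\begin{gather*}
Y(\xv-\yv)\psi(\xv)=\psi(\yv)\,Y(\xv-\yv)+\int_{\R^3}\dd\zv\,\mu(\yv,\zv)\,Y(\xv-\yv-\zv),\\
\mu(\yv,\zv)=-\frac1{4\pi}\big(2\nabla Y(\zv)\cdot\nabla\psi(\yv+\zv)+Y(\zv)\Delta\psi(\yv+\zv)\big).
\end{gather*}
For $\yv$ on the axis, \eqref{eq:psi} gives $|\mu(\yv,\zv)|\leq C\alpha^{-1/2}D(\yv)^{-1}G(\zv)$, where
\[
G=\jp\zv\big(|\nabla Y|+(1+\rho^{-1/2})Y\big)\in L^1(\R^3).
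\]
On a window $J$,
\begin{equation}\label{eq:frac}
\int_J\frac{\dd\tau}{D(c_\sigma(\tau)\ev)}\leq C\int_J\frac{\dd\tau}{1+A^{2/3}\sin^2(\omega\tau+\theta+\sigma)}\leq C.
\end{equation}
Take $\yv=c_\sigma(\tau)\ev$. As functions of $\tau\in J$, the amplitudes $\psi(\yv)$ and $\mu(\yv,\zv)/G(\zv)$ then have $L^\infty$ and $L^1$ norms $O(A^{-1/2})$. We apply Lemma \ref{lem:source} and integrate over $\zv$ and $\sigma$, obtaining
\begin{equation}\label{eq:window}
\Big\|\int_J\dd\tau\,U(t,\tau)\int\dd\nu(\sigma)\,Y(\xv-c_\sigma(\tau)\ev)\psi(\tau)\Big\|\leq CA^{-5/6}\log A.
\end{equation}
In Duhamel's formula this source is multiplied by $e^{i\Phi}$. By \eqref{eq:psi}, $\|Y(\cdot-\yv)\psi\|\leq C\alpha^{-1/2}D(\yv)^{-1}$. So by \eqref{eq:Phi} and \eqref{eq:frac}, this factor changes the left side of \eqref{eq:window} by at most $CA^{-1}$.

Finally, divide $[s,t]$ into consecutive windows of maximal length, the last of which may be shorter. On a window of maximal length, $A^{-5/6}\log A\leq C\int_J\alpha^{-7/6}\log\alpha$. The last window contributes $O((\min\alpha)^{-1/2})$. By \eqref{eq:Phi}, so does the removal of $e^{i\Phi}$ at the times $s$ and $t$.
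\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{thm:eff}]
Let $\kappa$ be given by Proposition \ref{pro:ad} for the parameters $1$ and $v_*$. Choose $\alpha_*\geq\max\{2,(2v_*)^{3/2}\}$ with $v_*^2\alpha_*^{-\delta/2}\leq\kappa$. Then \eqref{eq:eff} follows from Proposition \ref{pro:osc} and the second bound in \eqref{eq:ad}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:perm}]
Apply Theorem \ref{thm:eff} on a half-line where $\alpha\geq\alpha_*$. The unit vectors $U(t_0,t)e^{-i\vartheta(t)}\Psi_t$ satisfy Cauchy's criterion as $t\to\infty$, and $u_0$ is their limit. Dressed states with different $m$ are orthogonal at all times, and hence so are the limits.

For $\alpha=Ft^\beta$ with $\beta<1$, we have $|\alpha^{(k)}|\leq C(1+\alpha)^{1-k/\beta}$. So \eqref{eq:slow} holds for $v$ large and $\delta\leq2/\beta-2$. For $\beta=1$ it holds for every $\delta$. The integral converges when $\beta>6/7$.
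\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pulse}]
The envelope $\alpha(t)=a(vt)$ is $v$-slow, and
\begin{equation}\label{eq:exposure}
\int\dd t\,(1+\alpha)^{-8/7}\leq M/v.
\end{equation}
Let $\varepsilon'>0$. We choose $\alpha_0$, $v$, $\alpha_1$ and $\omega_0$ in this order, independently of $a\in\mathscr P_M$ and $\theta$.

\emph{Choice of $\alpha_0$.} Let $\alpha_0\in(0,1)$. On the at most two intervals where $\alpha\leq\alpha_0$, let $\psi=e^{-i\int^te_\alpha}\varphi_\alpha$. The total variation of $\alpha$ there is at most $2\alpha_0$. By Lemma \ref{lem:gap}, the integral of $\|(i\partial_t-\cH_\alpha)\psi\|$ over these intervals is at most $C\alpha_0$, with $C$ independent of $\alpha_0$. Fix $\alpha_0$ so that this is at most $\varepsilon'$.

\emph{Choice of $v$.} On the interval where $\alpha>\alpha_0$, let $\psi$ be given by Proposition \ref{pro:ad} with $\alpha_*=\alpha_0$ and $v_*=1$, which applies for $v$ small. By \eqref{eq:ad} and \eqref{eq:exposure}, the integral of $\|(i\partial_t-\cH_\alpha)\psi\|$ over this interval is at most $CMv$.

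On all the intervals, $\psi(t)$ agrees with $\Psi_t$ up to a phase and an error that tends to zero uniformly as $v\to0$. This follows from \eqref{eq:ad} and from the compactness of $\{\varphi_\alpha\}_{\alpha\leq1}$ in $L^2$. We adjust constant phases so that $\psi(0)=\varphi_0$ and the jumps of $\psi$ at the junctions also tend to zero. For all sufficiently small $v$, the integral, the error and the jumps are each at most $\varepsilon'$. Fix such a $v$.

\emph{Choice of $\alpha_1$.} On the interval where $\alpha\geq\alpha_1$, apply Proposition \ref{pro:osc} with $\omega_*=1$. By \eqref{eq:exposure}, for $\alpha_1$ large the error accumulated there is at most
\[
C\alpha_1^{-1/2}+C\,\frac Mv\,\alpha_1^{-1/42}\log\alpha_1,
\]
for all $\omega\geq1$. Fix $\alpha_1$ so that this is at most $\varepsilon'$.

\emph{Choice of $\omega_0$.} By \eqref{eq:exposure}, the set where $\alpha\leq\alpha_1$ has length at most $M(1+\alpha_1)^{8/7}/v$. It splits into at most four intervals on which $\psi$ is Lipschitz in $L^2$ and uniformly bounded in $H^2$, hence in $L^\infty$. On these intervals we use \eqref{eq:gauge} with a small $r$. Since $\|Y_r\|\leq Cr^{1/2}$, all terms on its right side other than the first have total norm at most $Cr^{1/2}+C_r/\omega$. Also $\|\Phi\|_\infty\leq C_r/\omega$. Choosing first $r$ small and then $\omega_0$ large, we make the total contribution of these errors at most $\varepsilon'$ for $\omega\geq\omega_0$.

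By \eqref{eq:duhamel} and unitarity, the errors of the successive intervals add up. At all times, $U(t,0)\varphi_0$ therefore differs from $\Psi_t$, up to a phase, by at most $7\varepsilon'$. Taking $\varepsilon'=\varepsilon/14$ proves the first claim. At both ends of a finite pulse $\alpha=\dot\alpha=0$, so $\Psi_t=\varphi_0$ and the two frames agree. This gives the second claim.
\end{proof}

\end{document}
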